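# Baxter $Q$-operators, instanton counting, and the exact spectrum of the periodic $q$-Toda chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the exact quantization conditions conjectured by Hatsuda and Mariño for the periodic $q$-deformed Toda chain, for every number of particles and every real Planck constant. The conditions involve the Nekrasov–Shatashvili free energy of five-dimensional $SU(N)$ gauge theory and its modular dual. We label the whole joint spectrum by $\mathbb Z_{\ge0}^{N-1}$ and show that each level is real analytic in the coupling. At weak coupling, the conjectured series converge at every level and give the entire spectrum. At arbitrary coupling they converge and give the eigenvalues for all but finitely many levels, and the remaining levels are their analytic continuations.

## 1. Introduction and summary

The $q$-deformed, or relativistic, Toda chain is the basic example of a cluster integrable system [GK]. For the open chain, the Baxter operator is a product of quantum dilogarithms and the spectral decomposition is known [KLS, SS]. Jeong, Kimura and Lee [JKL] extended this operator to open chains with flavors. They compared its scalar $Q$-function with the perturbative part of a defect in five-dimensional gauge theory, and left finite gauge coupling open.

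At finite coupling the chain closes and its spectrum becomes discrete. Already without flavors, the description of this spectrum is a conjecture, due to Hatsuda and Mariño [HM]. It completes the proposal of Nekrasov and Shatashvili [NS], whose five-dimensional free energy has poles at a dense set of real Planck constants. This paper proves the conjecture.

Fix $N\ge2$, $b>0$ and $\rho\in\mathbb R$, and put
$$\mathbf e(x)=e^{2\pi bx},\qquad \hbar=2\pi b^2,\qquad q=e^{\pi ib^2},\qquad R=\mathbf e(-\rho),\qquad \mathfrak q=R^{2N}.$$
With $p_k=(2\pi i)^{-1}\partial/\partial x_k$, $k\in\mathbb Z/N$, the Hamiltonians are defined by
$$L_k=\begin{pmatrix}1-X\mathbf e(p_k)&-RX\,\mathbf e(p_k+x_k)\\ R\,\mathbf e(-x_k)&0\end{pmatrix},\qquad \mathbf t(X)=\operatorname{Tr}L_N\cdots L_1=\sum_{k=0}^N(-X)^kH_k. \tag{1.1}$$
These are the Hamiltonians of [HM], with the sites in reverse order. They act on $L^2(\mathbb R^N/\mathbb R\mathbf 1)$, where $\mathbf 1=(1,\dots,1)$, so that $H_0=H_N=1$. Each $H_k$ is a sum of positive exponentials, and we take its Friedrichs extension.

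Our first statement defines the quantum numbers.

**Theorem 1.1** (Proposition 2.2, Theorem 2.4). For every $b>0$ there is an orthonormal basis of joint eigenvectors $\psi_{\mathbf n}(\rho)$, $\mathbf n\in\mathbb Z_{\ge0}^{N-1}$. The vectors and their eigenvalues $E_{k,\mathbf n}(\rho)$ are real analytic in $\rho\in\mathbb R$. If $\sum_k(-X)^kE_{k,\mathbf n}=\prod_k(1-\tau_kX)$, with the $\tau_k$ suitably ordered, then
$$\lim_{\rho\to\infty}\rho\log(\tau_k/\tau_{k+1})=\pi b(n_k+1)/N.$$

To state the conjecture, let $a_1>\dots>a_N$ have sum zero, and set
$$\alpha_k=\mathbf e(a_k),\qquad T_{kl}=2\pi b(a_k-a_l),\qquad T_k=T_{k,k+1}\ \ (k<N),\qquad T_N=-\log\mathfrak q.$$
Let $W=\lim_{q_2\to1}(1-q_2)\log Z$. Here $Z$ is the instanton partition function (4.1), with $q_1=q^2$ and counting parameter $\mathfrak z=(-q)^N\mathfrak q$. The sign in $\mathfrak z$ is the B-field of [HM]. The free energy has two parts:
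$$F^{\rm pert}=\frac1\hbar\sum_{k<l}\Big[\frac{T_{kl}^3}{6}+\frac{T_NT_{kl}^2}{2N}-\Big(\frac{\pi^2}3+\frac{\hbar^2}{12}\Big)T_{kl}\Big],\qquad F^{\rm BPS}=-\sum_{k<l}\sum_{w\ge1}\frac{\cot(w\hbar/2)}{w^2}e^{-wT_{kl}}-iW.$$
With $C_{kj}$ the Cartan matrix of $SU(N)$, the conjectured conditions are
$$\sum_{j=1}^{N-1}C_{kj}\frac{\partial}{\partial T_j}\Big[F^{\rm pert}(T,\hbar)+F^{\rm BPS}(T,\hbar)+\frac{\hbar}{2\pi}F^{\rm BPS}\Big(\frac{2\pi T}{\hbar},\frac{4\pi^2}{\hbar}\Big)\Big]=2\pi\Big(n_k+\frac12\Big) \tag{1.2}$$
for $1\le k<N$. The eigenvalues should then be the values $E_k(\mathbf a,\rho)$ of the inverse quantum mirror map, recalled in Section 4.2. As in [HM], the two BPS terms are added class by class, so that their poles cancel.

Fix $\rho_0\in\mathbb R$ and a compact interval $\mathcal B\subset(0,\infty)$ with nonempty interior. Put $\Lambda=2N\rho+a_1-a_N$ and
$$\mathcal U=\{(\mathbf a,\rho):\ \rho\ge\rho_0,\quad \Lambda>\Lambda_0,\quad a_k-a_{k+1}>\Lambda^{-2}\text{ for all }k\}.$$
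This convex set contains the large radius region, where $T_1,\dots,T_{N-1}$ are all large.

**Theorem 1.2** (Proposition 4.5). If $\Lambda_0$ is large enough, the series in (1.2) and the series $E_k(\mathbf a,\rho)$ converge on $\mathcal U$ for every $b\in\mathcal B$. Their sums are real analytic in $(\mathbf a,\rho)$ and continuous in $b$.

Our main result is the following.

**Theorem 1.3** (Section 5). For $\Lambda_0$ large enough there is a constant $n_0$ with the following property. Let $b\in\mathcal B$, $\rho\ge\rho_0$ and $\mathbf n\in\mathbb Z_{\ge0}^{N-1}$ satisfy $\rho+n_1+\dots+n_{N-1}\ge n_0$. Then (1.2) has exactly one solution $\mathbf a$ with $(\mathbf a,\rho)\in\mathcal U$, and
$$E_{k,\mathbf n}(\rho)=E_k(\mathbf a,\rho),\qquad k=1,\dots,N-1.$$

Thus, for every $N$ and every $\hbar>0$:

1. For $R\le R_0(N,\hbar)$, the conditions (1.2) give the entire joint spectrum, with multiplicities.
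2. For any $R>0$, they give all but finitely many levels.
3. Every level, at every $R$, is the analytic continuation in $R$ of the level given by (1.2).

We do not claim that the series themselves converge at the finitely many levels omitted in the second statement. Chains with flavors and the other cluster systems of [FHM] are not treated.

The proof starts from a $Q$-operator, which turns each eigenvector into an entire solution of the Baxter equation. For almost every $b$ and very weak coupling, we express this solution through gauge-theoretic $Q$-functions. Their poles are dense on $N$ vertical lines, and (1.2) is the cancellation of their residues. The size of this weak coupling region depends on the arithmetic of $b$. We remove that dependence by adding one auxiliary flavor, which gives bounds on the BPS numbers, and by continuing analytically in $\rho$.

For the ordinary Toda chain, the corresponding conditions were derived in [PG, KT]. The conjecture grew out of the genus one conjectures of [GHM, WZH]; see [DKS] for results at $\hbar=2\pi$. The closest work is that of Babelon, Kozlowski and Pasquier. They constructed a $Q$-operator [BKP1] and solved the pair of dual Baxter equations for $|q|<1$ [BKP2], leaving aside real $\hbar$ and the comparison with [HM]. See also [KS] for $N=2$. The modular double form (5.2) of the solutions was proposed and tested by Sciarappa [Sc]. The relation between instanton sums and Baxter equations goes back to [Po, NPS], and the summation of BPS series into special functions to [LV, Ha]. We know of no earlier proof of (1.2) for $N\ge3$ at any real $\hbar$.

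### Organization of the paper

Section 2 defines the spectral problem and its quantum numbers. Section 3 constructs the $Q$-operator. Section 4 treats the gauge theory and proves convergence. Section 5 proves Theorem 1.3, and Section 6 gives examples. Appendix A collects the special functions, and Appendix B contains three deferred proofs. The letters $c,C$ denote positive constants that may change from line to line.

## 2. Periodic $q$-Toda chain

### 2.1. Hamiltonians as quadratic forms

Expanding (1.1) gives
$$H_k=\sum_{J,B}\mathbf e(\ell_{J,B}),\qquad \ell_{J,B}=\sum_{j\in J}p_j+\sum_{j\in B}(x_j-x_{j-1}-2\rho). \tag{2.1}$$
The sum runs over $B\subseteq J\subseteq\mathbb Z/N$ with $|J|=k$ and $(B-1)\cap J=\varnothing$.

Let $\mathcal D$ be the space of entire functions that decay faster than any exponential in every tube of bounded imaginary part. The expressions (2.1) preserve $\mathcal D$ and commute there by the Yang–Baxter equation [KLS]. We define the self-adjoint operator $H_k$ by the closed form $\sum\|\mathbf e(\ell_{J,B}/2)\psi\|^2$ on its maximal domain.

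Following [LST], we use coherent states. Let $G_z$, $z\in\mathbb R^{2N-2}$, be the phase space translates of the normalized Gaussian proportional to $e^{-\pi|x|^2}$. The map $V\psi(z)=\langle G_z,\psi\rangle$ is an isometry. Each marginal of $|V\psi|^2$ is a spectral measure convolved with a Gaussian. Hence, for every real affine function $\ell$ on phase space,
$$\|\mathbf e(\ell/2)\psi\|^2=e^{-\pi b^2|\nabla\ell|^2/2}\int\mathbf e(\ell(z))\,|V\psi(z)|^2dz, \tag{2.2}$$
with both sides possibly infinite.

**Lemma 2.1.** Fix $k$ and let $h=\max_{J,B}(0,\ell_{J,B})$.

1. The space $\mathcal D$ is a form core for every finite sum of positive exponentials.
2. The resolvent $(1+H_k)^{-1}$ is real analytic in $(b,\rho)$ in operator norm. It is compact for $k=1$.
3. Given $b_1$, there are $\sigma_0,C>0$ such that
$$\|e^{\phi+\pi bh}\,V(1+H_k)^{-1}\psi\|\le C\|e^{\phi-\pi bh}\,V\psi\|$$
for all $b\le b_1$, all $\rho$, and all real functions $\phi$ with Lipschitz constant at most $\sigma_0$.

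*Proof.* See Appendix B.1. ∎

**Proposition 2.2.** The resolvents of the $H_k$ commute. For each $b$ there is an orthonormal basis of joint eigenvectors that is real analytic in $\rho\in\mathbb R$.

*Proof.* Let $\mathcal D_\sigma=\{\psi:e^{\sigma|z|}V\psi\in L^2\}$. Under $V$, an exponential $\mathbf e(\ell)$ acts as a translation followed by multiplication by a function of modulus $\text{const}\cdot\mathbf e(\ell(z))$. So $H_k$ maps $\mathcal D_\sigma$ to $\mathcal D_{\sigma-Cb}$ when $\sigma\ge Cb$. By duality with $\mathcal D$, the Hamiltonians commute on $\mathcal D_{2Cb}$.

By Lemma 2.1(3), the resolvents preserve $\mathcal D_{\sigma_0}$, with $\sigma_0$ independent of $b\le1$. They therefore commute when $2Cb\le\sigma_0$. Lemma 2.1(2) extends this to all $b>0$.

As a function of $\rho$, the operator $H_1$ is a self-adjoint analytic family of type (B) with compact resolvent. It thus has a complete analytic eigenbasis [Ka, Chapter VII, §§3.5, 4.8]. Group together the vectors whose eigenvalues agree identically in $\rho$. Each group spans a finite-dimensional space, which is an eigenspace for all but countably many $\rho$. By continuity it is invariant under the other resolvents for every $\rho$. Diagonalize these in turn by Rellich's theorem for Hermitian matrices. ∎

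We call the members of this basis *branches*.

### 2.2. Decoupling limit

As $\rho\to\infty$, the particles behave like free fermions on a circle, as in Sutherland's asymptotic Bethe ansatz [Su]. We first show that no branch escapes this regime.

**Lemma 2.3.** Along each branch, $E_1(\rho)-N=O(\rho^{-2})$ as $\rho\to\infty$.

*Proof.* See Appendix B.2. ∎

For $\mathbf n\in\mathbb Z_{\ge0}^{N-1}$, define $\nu\in\mathbb R^N$ by $\nu_k-\nu_{k+1}=n_k+1$ and $\sum\nu_k=0$.

**Theorem 2.4.** The branches are in bijection with $\mathbb Z_{\ge0}^{N-1}$. Along the branch $\mathbf n$, for large $\rho$, the $\tau_k$ are real and
$$\rho(\tau_k-1)\to\pi b\nu_k/N. \tag{2.3}$$

*Proof.* Rescale $x=2\rho\xi$, and let $\mathcal A=\{\xi_j-\xi_{j-1}<1\text{ for all }j\}$. This simplex is a Weyl alcove. Its Dirichlet Laplacian has the complete orthogonal system of eigenfunctions
$$\Delta_\nu=\det\big(e^{2\pi i\nu_k(\xi_j-j)/N}\big)_{j,k}.$$
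For the elementary symmetric polynomials $e_k$ we have $e_k(p_\xi)\Delta_\nu=e_k(\nu/N)\Delta_\nu$.

We claim that the forms $2\rho^2(H_1-N)/(\pi b)^2$ converge to the Dirichlet form $|p_\xi|^2$ of $\mathcal A$. Take a family of unit vectors on which they are bounded. Since $\sum p_j=0$, we have $\sum\mathbf e(p_j)-N\ge c|p|^2$, so the family is bounded in $H^1$. With $h$ as in Lemma 2.1 for $k=1$, we also have $x_j-x_{j-1}-2\rho\le Nh$. Hence (2.2) gives
$$\big\langle\mathbf e\big((x_j-x_{j-1}-2\rho)/N\big)\big\rangle\le C\langle1+H_1\rangle. \tag{2.4}$$
The family is therefore precompact in $L^2$, and its limits lie in $H^1_0(\mathcal A)$. Fatou's lemma gives the lower bound for the forms.

For the upper bound, take $\chi\in C_c^\infty(\mathcal A)$ and put $\chi_\rho=e^{-|p|^2}\chi\in\mathcal D$, where $p=p_\xi/2\rho$. Moving the exponentials in $x$ through $e^{-|p|^2}$ onto $\chi$ shows that
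$$\|\mathbf e(\ell_{J,B})\chi_\rho\|=O(e^{-c\rho})\qquad\text{if }B\ne\varnothing. \tag{2.5}$$
So the forms evaluated on $\chi_\rho$ tend to the Dirichlet form of $\chi$. By the min-max principle, the eigenvalues converge with multiplicities. Eigenvectors with bounded rescaled eigenvalues converge along subsequences to Dirichlet eigenfunctions.

By Lemma 2.3 this applies to every branch. Let $\psi_\infty$ be a subsequential limit of a branch $\psi$. Taking linear combinations of the eigenvalue equations and using (2.5), we find
$$e_k\Big(\frac{\rho(\tau-1)}{\pi b}\Big)\langle\chi_\rho,\psi\rangle\longrightarrow\langle e_k(p_\xi)\chi,\psi_\infty\rangle.$$
Thus $\psi_\infty$ is a joint eigenfunction of the $e_k(p_\xi)$. Being a finite combination of the $\Delta_\nu$, it is a multiple of one of them, and (2.3) holds along the subsequence.

The possible limits in (2.3) form a discrete set, so by continuity $\nu$ does not depend on the subsequence. Orthogonality shows that different branches have different $\nu$. Counting the eigenvalues below a level outside the Dirichlet spectrum shows that every $\nu$ occurs. Finally, the $\tau_k$ are real because the polynomial is real and the limits in (2.3) are real and distinct. ∎

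## 3. Baxter $Q$-operator

Put $\varpi=(b+b^{-1})/2$, $c_b=i\varpi$ and $\gamma=\rho+c_b/2$. Let $S$ be the double sine function (A.1). For $x,y\in\mathbb R^N$, set
$$\xi_k=y_k-x_k,\qquad \xi'_k=x_k-y_{k+1},\qquad \sigma=\sum\xi_k=-\sum\xi_k'.$$
The kernel of the $Q$-operator is
$$\Psi_u(x,y)=e^{2\pi iu\sigma}\prod_{k=1}^NS(\xi_k+\gamma)\,S(\xi_k'+\gamma)\,e^{\pi i\xi_k\xi_k'}.$$
It comes from the triangularization method of [PG]; compare [BKP1].

**Proposition 3.1.** Let $u$ and $y$ be real, and let $X=\mathbf e(u)$. As functionals on $\mathcal D(\mathbb R^N)$ in the variable $x$,
$$\mathbf t(X)\Psi_u=R^Nq^{N/2}\Big[i^N\Psi_{u-ib}+i^{-N}X^N\,\mathbf e\big(\textstyle\sum p_k\big)\Psi_{u+ib}\Big]. \tag{3.1}$$

*Proof.* Let $f_k(x_k)$ be the $k$-th factor of $\Psi_u$, including $e^{2\pi iu\xi_k}$. The functional equation of $S$ gives
$$\big(1+\mathbf e(y_{k+1}-x-\gamma)\big)f_k(x+\tfrac{ib}2)=X\big(1+\mathbf e(x-y_k-\gamma)\big)f_k(x-\tfrac{ib}2).$$
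The same functional equation shows that the prefactors cancel the relevant poles. The left side is holomorphic for $-b/2\le\operatorname{Im}x\le0$, and the right side for $0\le\operatorname{Im}x\le b/2$. So the identity also holds for functionals on $\mathcal D$.

Put $\eta_k=\mathbf e(-y_k-c_b/2)$ and $M_k=\begin{pmatrix}1&0\\ \eta_k&1\end{pmatrix}$. Since $\mathbf e(c_b)=-q$, the identity says that the lower left entry of $M_{k+1}^{-1}L_kM_k$ annihilates $f_k$. The two diagonal entries then send $f_k$ to
$$R\eta_{k+1}^{-1}\mathbf e(-x_k)f_k\qquad\text{and}\qquad qRX\eta_{k+1}\mathbf e(p_k)\mathbf e(x_k)f_k.$$
The trace is the sum of the two products over $k$, which is (3.1). ∎

Write $\mathsf TF(u)=i^{-N}F(u+ib)$. For a polynomial $t$, write $\mathfrak t(u)=R^{-N}X^{-N/2}t(X)$ with $X=\mathbf e(u)$.

**Theorem 3.2.** Let $t(X)=\sum(-X)^kE_k$ be a joint eigenvalue. There is a nonzero entire function $Q$, real on $\mathbb R$, such that
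$$(\mathsf T+\mathsf T^{-1})Q=\mathfrak t\,Q. \tag{3.2}$$
For every $\varepsilon>0$, locally uniformly in $\operatorname{Im}u$, it satisfies
$$|Q(u)|\le C\exp\big(\pi N(|\operatorname{Im}u|-\varpi+\varepsilon)|\operatorname{Re}u|\big). \tag{3.3}$$

*Proof.* See Appendix B.3. ∎

## 4. Five-dimensional supersymmetric gauge theory

### 4.1. Instanton partition function

Let $\lambda$ be an $N$-tuple of partitions with $r$ boxes in total. Give the box $(i,j)$ of $\lambda^{(k)}$ the weight $s=\alpha_kq_1^{i-1}q_2^{j-1}$. Put $\mathsf V=\sum_{s\in\lambda}s$ and $\mathsf W=\sum\alpha_k$, and let $*$ invert all variables. The character
$$\mathsf W\mathsf V^*+q_1q_2\mathsf V\mathsf W^*-(1-q_1)(1-q_2)\mathsf V\mathsf V^*$$
is a sum of $2Nr$ monomials $w$, paired by $w\leftrightarrow q_1q_2/w$ [NY]. For $k\ne l$, exactly $|\lambda^{(k)}|+|\lambda^{(l)}|$ of them have the form $q_1^iq_2^j\alpha_k/\alpha_l$, and these have $|i|\le r$. For a function $g$ define
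$$Z[g]=\sum_\lambda\mathfrak z^{|\lambda|}\prod_w\frac1{1-w}\prod_{s\in\lambda}g(s),\qquad Z=Z[1]. \tag{4.1}$$
Let $\langle\cdot\rangle$ denote the normalized average for $Z[g]$. Put $\beta_i=\alpha_{i+1}/\alpha_i$ and $D(X)=\prod(1-\alpha_kX)$. We use three known results.

**(Z1) Factorization.** For $g=\prod_i(1-m_is)$,
$$\log Z[g]=\sum_{w\ge1}\frac{f(\mathfrak z^w,\beta^w,m^w,q_1^w,q_2^w)}{w(1-q_1^w)(1-q_2^w)},\qquad f\in\mathbb Z[m,q_1^{\pm1},q_2^{\pm1}][[\mathfrak z,\beta]].$$
This is an instance of [Ok, Lemma 5.3.4]: for a factorizable sequence of equivariant sheaves on $\operatorname{Sym}^r\mathbb C^2$, the generating series of Euler characteristics is the plethystic exponential of $\chi(\mathbb C^2,\mathcal G)$ for some class $\mathcal G$. To apply it, localize (4.1) to the fixed locus of the framing torus, a union of products of Hilbert schemes. The normal bundle is represented by Ext complexes of the universal subschemes. These complexes and the tautological bundle are additive over disjoint supports, so the direct image of the localized class is factorizable.

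**(Z2) Integral representation** [FM]. Let $|q_1|,|q_2|<1$. Take a circle with all $\alpha_k$ inside and all $\alpha_k/q_1q_2$ outside, and let $g$ be holomorphic on the closed disc. The coefficient of $\mathfrak z^r$ in $Z[g]$ is
$$\frac{(1-q_1q_2)^r}{r!\,(1-q_1)^r(1-q_2)^r}\oint\prod_{i=1}^r\frac{g(s_i)\,ds_i/(2\pi is_i)}{\prod_k(1-\alpha_k/s_i)(1-q_1q_2s_i/\alpha_k)}\prod_{i\ne j}\frac{(s_i-s_j)(s_i-q_1q_2s_j)}{(s_i-q_1s_j)(s_i-q_2s_j)}.$$

**(Z3) The $qq$-character** [Ne, KP]. Put
$$\mathcal K(X)=\prod_{s\in\lambda}\frac{1-q_2sX}{1-sX},\qquad \mathcal Y(X)=D(X)\frac{\mathcal K(X)}{\mathcal K(q_1X)}.$$
If $\prod\alpha_k=1$ and $g$ is a Laurent polynomial, then
$$\Big\langle\mathcal Y(X)+\mathfrak z(-X)^N\,g\big(1/(q_1q_2X)\big)\,\mathcal Y(q_1q_2X)^{-1}\Big\rangle$$
has no poles in $X\in\mathbb C^\times$.

We now add one auxiliary flavor by taking $g=1-m/s$. The pure theory is the case $m=0$.

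**Proposition 4.1.** Let $|q_1|=1$, with $q_1$ not a root of unity. Let the $|\alpha_k|$ be distinct and $\prod\alpha_k=1$. The limits
$$W=\lim_{q_2\to1}(1-q_2)\log Z[g]=\sum_{r\ge1}W_r\mathfrak z^r,\qquad K(X)=\lim_{q_2\to1}\langle\mathcal K(X)\rangle=1+\sum_{r\ge1}K_r(X)\mathfrak z^r$$
exist coefficientwise. Put $Y(X)=D(X)K(X)/K(q_1X)$. Then:

1. The series $t(X)=Y(X)+\mathfrak z(-X)^N(1-mq_1X)/Y(q_1X)$ is a polynomial of degree $N$ in $X$.
2. The product $K_r(X)\prod_{j=0}^{r-1}D(q_1^jX)$ is a polynomial of degree at most $Nr$ that vanishes at $X=0$.
3. We have $(\mathfrak z\partial_{\mathfrak z}-m\partial_m)W=-\log K(1/m)$.
4. Let $m=0$, and let $K^\vee$ be $K$ with $\alpha$ replaced by $\alpha^{-1}$. Then
$$\alpha_k\partial_{\alpha_k}W=\log K^\vee(q_1\alpha_k)-\log K(q_1/\alpha_k). \tag{4.2}$$
5. For $m=0$, $\alpha_k>0$, $q_1=q^2$ and $\mathfrak z=(-q)^N\mathfrak q$, each $W_r\mathfrak z^r$ is purely imaginary.

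*Proof.* By (Z1), $(1-q_2)\log Z[g]$ is regular at $q_2=1$ for polynomial $g$. Each coefficient involves only finitely many values of $g$. By polynomial interpolation, regularity persists for any $g$ holomorphic near the points $\alpha_kq_1^i$ that occur, with holomorphic dependence on parameters.

Write $W[g]$ for the limit. If $g'=1+(1-q_2)\eta+O((1-q_2)^2)$, it follows that
$$\Big\langle\prod_{s\in\lambda}g'(s)\Big\rangle\longrightarrow\exp\big(\partial_\epsilon W[ge^{\epsilon\eta}]\big|_{\epsilon=0}\big). \tag{4.3}$$
The exponent is linear in $\eta$, so such averages multiply in the limit. The observable $\mathcal K(X)$ corresponds to $\eta=sX/(1-sX)$.

Part 1 now follows from (Z3) and the behavior at $X=0,\infty$. Part 2 follows because the product defining $\mathcal K$ telescopes in the $q_2$ direction. The derivative in part 3 is the variation $\eta=1/(1-m/s)$, which equals $-sX/(1-sX)$ at $X=1/m$.

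For part 4, replace $\alpha_k$ by a new variable $\alpha'_k$ in the factors $1-q_1q_2s_i/\alpha_k$ of (Z2). This amounts to a choice of $g$, and defines $Z(\alpha,\alpha')$. By (4.3),
$$\alpha_k'\partial_{\alpha_k'}W=-\log K(q_1/\alpha_k)\qquad\text{at }\alpha'=\alpha.$$
The substitution $s_i\mapsto1/(q_1q_2s_i)$ gives $Z(\alpha,\alpha')=Z(1/\alpha',1/\alpha)$, an identity of rational functions at each order. This computes the derivative in $\alpha_k$. The sum of the two derivatives is (4.2).

In particular, $Z$ is invariant under $\alpha\mapsto\alpha^{-1}$. Together with the pairing of the weights, this gives $W_r(q_1^{-1})=-q_1^{Nr}W_r(q_1)$, and part 5 follows. ∎

### 4.2. Quantum mirror map

Let $|q_1|=1$, $|m|\le1$ and $0<\delta\le1$. Assume
$$\prod\alpha_k=1,\qquad e^{-N}\le|\alpha_k|\le e^N,\qquad |\alpha_k/\alpha_{k+1}|\ge e^\delta.$$
Let $\operatorname{av}_k$ be the mean over the circle $|X|=e^{\delta/2}/|\alpha_k|$ for $1\le k\le N$. Let $\operatorname{av}_0$ be the mean over $|X|=e^{-\delta/2}/|\alpha_1|$. For $\varsigma\in\mathbb C^{N+1}$ put
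$$t(X)=e^{\varsigma_0}\prod_k(1-e^{\varsigma_k}\alpha_kX),\qquad \omega(X)=\frac{\mathfrak z(-X)^N(1-mq_1X)}{t(X)\,t(q_1X)}.$$
On any circle where $\omega$ is small, a continued fraction gives the unique solution $y$ near $1$ of
$$y(X)=1-\omega(X)/y(q_1X). \tag{4.4}$$
The *period equations* are
$$\operatorname{av}_k\log(ty/D)=\varsigma_0+\dots+\varsigma_k+\operatorname{av}_k\log y=0,\qquad 0\le k\le N. \tag{4.5}$$
For $m=0$, they say that the numbers $\log(\alpha_1\cdots\alpha_k)$ are the quantum A-periods of the Baxter equation. This is the quantum mirror map of [ACDKV, HM].

**Lemma 4.2.** There is $c=c(N)>0$ such that, for $|\mathfrak z|\le c\delta^{2N+1}$, the equations (4.5) have exactly one solution with all $|\varsigma_k|\le\delta/8$. It is holomorphic in $(\mathfrak z,m)$ and of size $O(|\mathfrak z|\delta^{-2N})$. If $q_1$ is not a root of unity, the Taylor series of $t$ and $ty$ are the series $t$ and $Y$ of Proposition 4.1.

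*Proof.* For $|\varsigma_k|\le\delta/4$ we have $|t|\ge c\delta^N$ on the circles. Hence $\log y=O(|\mathfrak z|\delta^{-2N})$ there. By Cauchy's estimate, (4.5) is the fixed point equation of a contraction of the smaller polydisc.

The series of Proposition 4.1 solve (4.4) by part 1. They solve (4.5) because $\log(Y/D)=\log K(X)-\log K(q_1X)$ has mean zero on every circle. The formal solution is unique. ∎

For $m=0$, $q_1=q^2$ and $\mathfrak z=(-q)^N\mathfrak q$, write the series $t$ as
$$t(X;\alpha)=\sum_k(-X)^kE_k(\mathbf a,\rho).$$
This is the inverse quantum mirror map.

**Lemma 4.3.** For these values of the parameters, the means of $\log y$ are real whenever $t$ is a real polynomial. Moreover $t(X;\alpha^{-1})=(-X)^Nt(1/X;\alpha)$.

*Proof.* Let $y'$ be the backward continued fraction, $y'(q_1X)=1-\omega(X)/y'(X)$. With $\kappa(X)=\omega(X)/(y'(X)y(q_1X))$, we have
$$y(X)\big(1-\kappa(X/q_1)\big)=y(X)+y'(X)-1=y'(X)\big(1-\kappa(X)\big).$$
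So $\log y$ and $\log y'$ have the same means. If $t$ is real, then $y'(X)=\overline{y(\bar X)}$, which gives the first claim. The continued fraction of the polynomial $(-X)^Nt(1/X)$ is $y'(1/X)$. Hence this polynomial solves the period equations for $\alpha^{-1}$. ∎

### 4.3. Convergence of the BPS expansion

By (Z1), the pure theory has integers $\Omega_{r,d,j}$, with $r\ge1$, $d\in\mathbb Z_{\ge0}^{N-1}$ and $j\in\mathbb Z$, such that
$$W=\sum_{r,d,j}\Omega_{r,d,j}\sum_{w\ge1}\frac{(\mathfrak z^r\beta^dq_1^j)^w}{w^2(1-q_1^w)}. \tag{4.6}$$
For $k<N$, the number $(-1)^kE_k$ is the coefficient of $X^k$ in $Y$. So we can also write
$$E_k=e_k(\alpha)+\alpha_1^k\sum_{r\ge1,\,d}E_{k,r,d}(q_1)\,\mathfrak z^r\beta^d,$$
with coefficients rational in $q_1$.

**Proposition 4.4.** Both kinds of coefficients vanish unless $d_i\ge r$ for all $i$. Also $\Omega_{r,d,j}=0$ for $|j|>r|d|+1$. There are $C,M$ depending only on $N$ such that, for all $0<\delta\le1$ and $|q_1|=1$,
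$$|\Omega_{r,d,j}|+|E_{k,r,d}(q_1)|\le(C\delta^{-M})^re^{\delta|d|}.$$

*Proof.* The term $\lambda$ of (4.1) is divisible by $\prod_{k<l}(\alpha_l/\alpha_k)^{|\lambda^{(k)}|+|\lambda^{(l)}|}$, hence by $(\beta_1\cdots\beta_{N-1})^r$. Its coefficient of $\beta^d$ has poles of order at most $r|d|$ at $q_1=0,\infty$. These properties survive products and plethystic logarithms. This proves the vanishing statements.

Take all $|\beta_i|=e^{-\delta}$. Lemma 4.2 and Cauchy's estimate bound $E_{k,r,d}$. In particular, these rational functions have no poles on the unit circle.

To bound $W$, restore the auxiliary flavor and write $\log(Y/D)=\sum_{j\ge1}y_jX^j$. By Lemma 4.2 this function is uniformly bounded for $|X|\le e^{-N-1}$, $|m|\le1$ and $|\mathfrak z|\le c\delta^{2N+1}$. Furthermore
$$\log K(X)=\sum_{j\ge1}\frac{y_jX^j}{1-q_1^j}. \tag{4.7}$$
The coefficient of $\mathfrak z^r$ in $y_j$ is a polynomial in $m$ of degree at most $r$. Expand Proposition 4.1(3) at $m=\infty$ and take the constant term. This gives the finite sum
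$$r\,W_r|_{m=0}=-\sum_{j=1}^r\frac{[\mathfrak z^rm^j]\,y_j}{1-q_1^j}.$$
Cauchy's estimate and Möbius inversion of (4.6) now yield
$$\Big|\sum_j\Omega_{r,d,j}q_1^j\Big|\le(C\delta^{-2N-1})^re^{\delta|d|}\max_{1\le j\le r}|1-q_1^j|^{-1}.$$

Put $L=2r|d|+3$, and evaluate at the $L$ solutions of $q_1^L=e^{2\pi i/(r+1)}$. At these points the maximum is at most $(r+1)L$. Discrete Fourier inversion bounds each $\Omega_{r,d,j}$. The polynomial factors are absorbed by halving $\delta$ and enlarging $C$ and $M$. ∎

Let $\theta$ be the phase (A.5), and put $d_0=d_N=0$. Define
$$\Phi_k=4\pi N\rho\,a_k+\sum_{l\ne k}\theta(a_k-a_l)+\Phi_k^{\rm inst},$$
$$\Phi_k^{\rm inst}=i\sum_{r,d,j}\Omega_{r,d,j}(d_{k-1}-d_k)\log\varphi\Big(-2Nr\rho-\sum_id_i(a_i-a_{i+1})+(Nr+2j-1)c_b\Big).$$
A tilde will denote the substitution $b\mapsto1/b$ at fixed $\mathbf a,\rho,u$. Call $b$ *Diophantine* if $|1-q^{2j}|$ and $|1-\tilde q^{2j}|$ are at least $cj^{-2}$ for all $j\ge1$. Almost every $b$ is Diophantine.

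Since $\mathfrak z=\mathbf e(Nc_b-2N\rho)$, formula (A.3) gives, class by class,
$$i\Phi_k^{\rm inst}=\alpha_k\partial_{\alpha_k}W+\tilde\alpha_k\partial_{\tilde\alpha_k}\widetilde W. \tag{4.8}$$
Together with (A.6), this shows that the left side of (1.2) is $\Phi_k-\Phi_{k+1}-\pi$. So the conjectured conditions, with their poles cancelled, read
$$\Phi_k-\Phi_{k+1}=2\pi(n_k+1),\qquad 1\le k<N. \tag{4.9}$$

**Proposition 4.5.** For $\Lambda_0$ large, the series $\Phi_k^{\rm inst}$ and $E_k$ converge absolutely and locally uniformly on $\mathcal U\times\mathcal B$. They are analytic in $(\mathbf a,\rho)$ and continuous in $b$. The function $\Phi_k^{\rm inst}$ is real, and it and its first derivatives are $O(e^{-c\Lambda})$. For Diophantine $b$, the two series in (4.8) also converge separately.

*Proof.* The argument of $\varphi$ has real part
$$-r\Lambda-\sum_i(d_i-r)(a_i-a_{i+1}).$$
Use (A.4), and Proposition 4.4 with $\delta$ a small multiple of $\Lambda^{-2}$. The terms with a given $r$ then have total size at most $(C\Lambda^{C}e^{-c\Lambda})^r$. The same bound holds for complex $(\mathbf a,\rho)$ within distance $\Lambda^{-2}/4$, and for the series multiplying $\alpha_1^k$ in $E_k$. This gives convergence, analyticity and the bounds on derivatives.

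For Diophantine $b$, the small denominators cost only a power of $w$, so the two series converge separately. Reality follows from Proposition 4.1(5) for such $b$, and by continuity for all $b$. ∎

## 5. Exact quantization conditions

### 5.1. Weak coupling

In this subsection $b$ is Diophantine, the branch $\mathbf n$ is fixed, and $\rho$ is large. Constants may depend on $b$ and $\mathbf n$.

Let $t=\prod(1-\tau_kX)$ be the eigenvalue of the branch. By Theorem 2.4, the $\tau_k$ are positive with gaps of order $1/\rho$, while $\mathfrak z$ is exponentially small. Define $\alpha$ by
$$\alpha_1\cdots\alpha_k=\tau_1\cdots\tau_k\exp(\operatorname{av}_k\log y),$$
with the means taken on circles separating the roots. By Lemma 4.3, $\alpha_k=\mathbf e(a_k)$ with $a_k$ real. Since $y$ extends to $X=0,\infty$ with value $1$, the innermost and outermost means vanish. So $\sum a_k=0$. Lemma 4.2, with $\delta$ of order $1/\rho$, gives
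$$t=t(X;\alpha),\qquad 2N\rho\,\mathbf a\to\nu. \tag{5.1}$$

**Lemma 5.1.** Off the circles $|\alpha_kX|=1$, the series $K$ converges to
$$K(X)=1+\sum_{k=1}^N\sum_{j\ge0}\kappa_{kj}\frac{\alpha_kq_1^jX}{1-\alpha_kq_1^jX},\qquad|\kappa_{kj}|\le e^{-c\rho(j+1)}.$$
The same holds for $K^\vee$, $\widetilde K$ and $\widetilde K^\vee$.

*Proof.* By (4.7) and the Diophantine condition, $|K_r(X)|\le(C\rho^{2N+1})^r$ on a fixed small disc. So the coefficients of the polynomial in Proposition 4.1(2) obey a bound of the same form.

To compute the partial fractions of $K_r$, we divide by the other factors of the denominator. Those with $l\neq k$ are each at least $c/\rho$ in modulus. Those with $l=k$ have a product of modulus $|(q_1;q_1)_j(q_1;q_1)_{r-1-j}|$. This is at least $C^{-r}$, because Euler's series
$$\sum_{j\ge0}\frac{x^j}{(q_1;q_1)_j}=\exp\sum_{j\ge1}\frac{x^j}{j(1-q_1^j)}$$
converges for $|x|<1$.

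Thus the partial fraction coefficients of $K_r$ are at most $(C\rho^{3N})^r$. The pole with index $j$ occurs only when $r>j$. Summing against $\mathfrak z^r$ proves the lemma. ∎

Off the lines $\operatorname{Re}u=-a_k$, define the holomorphic functions
$$\begin{aligned}f^+(u)&=e^{2\pi iN\rho u}\prod_kS(c_b+u+a_k)\;K(q_1X)\,\widetilde K(\tilde q_1\widetilde X),\\ f^-(u)&=e^{-2\pi iN\rho u}\prod_kS(c_b-u-a_k)\;K^\vee(q_1/X)\,\widetilde K^\vee(\tilde q_1/\widetilde X).\end{aligned} \tag{5.2}$$
The functional equation of $S$ gives $\mathsf T^{-1}f^+/f^+=R^{-N}X^{-N/2}Y(X)$. By Proposition 4.1(1), $f^+$ solves (3.2). By Lemma 4.3, so does $f^-$. By symmetry, both solve the dual equation
$$(\widetilde{\mathsf T}+\widetilde{\mathsf T}^{-1})f^\pm=\tilde{\mathfrak t}_0f^\pm,$$
where $\tilde t_0$ is the dual of $t(X;\alpha)$.

**Theorem 5.2.** For all large $\rho$, the vector $\mathbf a$ satisfies (4.9).

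*Proof.* Let $Q$ be given by Theorem 3.2. Call a vertical line *good* if it lies in $|\operatorname{Re}u|\le1$, at distance at least $\rho^{-2}$ from every $-a_k$.

*Step 1: decomposition.* On good lines the factors $K$ in (5.2) are $1+O(e^{-c\rho})$. Hence an upward shift by $ib$ or $i/b$ multiplies $|f^+|$ by at most $e^{-c\rho}$, and $|f^-|$ by at least $e^{c\rho}$.

So $f^\pm$ form a basis of solutions of (3.2). On each strip of good lines,
$$Q=A^+f^++A^-f^-$$
with unique holomorphic $ib$-periodic coefficients $A^\pm$. Since $|Q(\bar u)|=|Q(u)|$, neither coefficient vanishes identically. From now on we discard the finitely many lines containing their zeros.

*Step 2: the dual equation.* We use a Wronskian, as in the monodromization method of [BF]. Consider
$$\mathcal C(u)=Q(u+ib+i/b)\,Q(u)-(-1)^NQ(u+ib)\,Q(u+i/b).$$
It is $ib$-periodic by (3.2), because $\mathfrak t(u+i/b)=(-1)^N\mathfrak t(u)$. By (3.3) it grows more slowly than any exponential in the strip $|\operatorname{Im}u+\varpi|\le b/2$. Hence $\mathcal C$ is constant.

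Suppose $\mathcal C=0$. Then $Q(u+i/b)/Q(u)$ has multiplier $(-1)^N$ under $u\mapsto u+ib$, as do the ratios $f^\pm(u+i/b)/f^\pm(u)$. By uniqueness of the decomposition, $A^-f^-/A^+f^+$ is $i/b$-periodic. This contradicts its exponential growth along a good line. So $\mathcal C\neq0$.

Put $\tilde{\mathfrak t}=(\widetilde{\mathsf T}+\widetilde{\mathsf T}^{-1})Q/Q$. The identity $\mathcal C(u)=\mathcal C(u-i/b)$ says that $\tilde{\mathfrak t}(u+ib)=(-1)^N\tilde{\mathfrak t}(u)$. Consequently
$$\mathcal C\,\tilde{\mathfrak t}(u)=i^N\big[Q(u-i/b)Q(u+ib+i/b)-Q(u+ib-i/b)Q(u+i/b)\big].$$
Thus $\tilde{\mathfrak t}$ is entire. By (3.3) it is $O(e^{(\pi N/b+\varepsilon)|\operatorname{Re}u|})$ for $-b\le\operatorname{Im}u\le0$. Therefore
$$\tilde{\mathfrak t}=\widetilde R^{-N}\widetilde X^{-N/2}\,\tilde t(\widetilde X)$$
for a real polynomial $\tilde t$ of degree at most $N$. By uniqueness of the decomposition, each of $A^\pm f^\pm$ solves the dual equation with coefficient $\tilde{\mathfrak t}$.

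*Step 3: $\tilde t=\tilde t_0$.* A solution of the dual equation grows by at most the factor $1+\max|\tilde{\mathfrak t}|$ per step along a line. The growth of $A^-f^-$ therefore forces $\max|\tilde{\mathfrak t}|\ge e^{c\rho}$ on every good line.

Keep only those good lines that are also at distance at least $\rho^{-2}$ from the zeros of $\tilde{\mathfrak t}$. On them,
$$\min|\tilde{\mathfrak t}|\ge c\rho^{-2N}\max|\tilde{\mathfrak t}|.$$
So the continued fraction $\tilde y$ of $\tilde t$ converges there and equals $1+O(e^{-c\rho})$.

Along each progression $u+i\mathbb Z/b$, the solution that decays upward is unique up to a factor, and its ratio $\widetilde{\mathsf T}^{-1}F/F$ is $\tilde{\mathfrak t}\tilde y$. Apply this to $F=A^+f^+$, and the same fact for $\tilde t_0$ to $f^+$. We obtain
$$\frac{\tilde t\,\tilde y}{\tilde t_0\,\tilde y_0}=\frac{A^+(u-i/b)}{A^+(u)}. \tag{5.3}$$
On the corresponding circle in $\widetilde X$, the right side has winding number zero. So $\tilde t$ and $\tilde t_0$ have equally many zeros inside each such circle.

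The lines we have kept meet every subinterval of $[-1,1]$ of length $5N\rho^{-2}$. It follows that $\tilde t$ has exactly one zero in a thin annulus around each circle $|\tilde\alpha_k\widetilde X|=1$. These zeros are real, since $\tilde t$ is real.

Let $l$ be the winding number of $A^+$ on one of our circles. The mean of the logarithm of the right side of (5.3) is $-2\pi il/b^2$ modulo $2\pi i$. By Lemma 4.3, the mean for the left side lies in $\mathbb R+\pi i\mathbb Z$. As $b^2$ is irrational, $l=0$.

Hence $\tilde t$ and $\tilde t_0$ have the same periods. Their constant terms and their zeros then agree up to $O(e^{-c\rho})$, and the uniqueness in Lemma 4.2 gives $\tilde t=\tilde t_0$.

*Step 4: residues.* By uniqueness of decaying solutions, $A^\pm$ are now also $i/b$-periodic. They are therefore nonzero constants. By analyticity, $Q=A^+f^++A^-f^-$ on the whole strip $-a_k<\operatorname{Re}u<-a_{k+1}$.

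Let $u$ tend to $-a_l$ along the real axis from within this strip, where now $l=k$ or $k+1$. By Lemma 5.1 and the Diophantine condition, dominated convergence applies to the factors $K$ in (5.2). They have nonzero limits, equal to the sums of their instanton series.

The factors $S(c_b\pm(u+a_l))$ have simple poles with opposite residues. By (4.2), (4.8) and (A.5),
$$\lim_{u\to-a_l}\frac{f^-(u)}{f^+(u)}=(-1)^Ne^{i\Phi_l}.$$
Since $Q$ is bounded near $-a_l$, this limit equals $-A^+/A^-$ for both values of $l$. Thus $\Phi_k-\Phi_{k+1}\in2\pi\mathbb Z$. By (5.1), this difference tends to $2\pi(n_k+1)$, which proves (4.9). ∎

### 5.2. Arbitrary coupling and Planck constant

Write $|\mathbf n|=\sum n_k$.

**Lemma 5.3.** For $\Lambda_0$ large there is $n_0$ with the following property. If $b\in\mathcal B$, $\rho\ge\rho_0$ and $\rho+|\mathbf n|\ge n_0$, then (4.9) has exactly one solution $\mathbf a_{\mathbf n}(\rho)$ in $\mathcal U$. It is analytic in $\rho$ and continuous in $b$, and $2N\rho\,\mathbf a_{\mathbf n}\to\nu$ as $\rho\to\infty$.

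*Proof.* We have $\theta'(x)=2\pi|x|+O(1)$. On vectors $v$ with $\sum v_k=0$, the quadratic form of the Jacobian of $\Phi$ is therefore
$$4\pi N\rho|v|^2+2\pi\sum_{k<l}(a_k-a_l)(v_k-v_l)^2+O(|v|^2).$$
Keep only the pairs separated by the largest gap $a_i-a_{i+1}$. This shows that the form is at least $(2\pi\Lambda/N-C)|v|^2$. The slices of $\mathcal U$ at fixed $\rho$ are convex, so solutions are unique. They are locally analytic by the implicit function theorem.

As $\rho\to\infty$, the map $v\mapsto\Phi(v/2N\rho)$ tends to $2\pi v$ in $C^1$ near $\nu$. So a solution with the stated limit exists for large $\rho$.

To continue it to smaller $\rho$, consider any solution in the closure of $\mathcal U$. Equation (4.9) gives
$$2\pi(n_k+1)\le C\Lambda(a_k-a_{k+1})+O(e^{-c\Lambda}).$$
Hence $a_k-a_{k+1}\ge c/\Lambda>\Lambda^{-2}$, and $|\mathbf n|\le C\Lambda^2$. Since also $\Lambda\ge2N\rho$, we get $\Lambda>\Lambda_0$ when $n_0$ is large. So the solution lies in $\mathcal U$.

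Summing (4.9) over $k$ gives
$$2\pi(a_1-a_N)^2\le2\pi|\mathbf n|+C(1+a_1-a_N),$$
so $\mathbf a$ stays bounded. The solution therefore continues over the whole stated range of $\rho$. Continuity in $b$ follows from compactness and uniqueness. ∎

*Proof of Theorem 1.3.* First let $b$ be Diophantine. By (5.1) and Theorem 5.2,
$$E_{k,\mathbf n}(\rho)=E_k(\mathbf a_{\mathbf n}(\rho),\rho) \tag{5.4}$$
for all large $\rho$. Both sides are analytic on the half-line $\rho\ge\max(\rho_0,n_0-|\mathbf n|)$, so (5.4) holds on all of it. This half-line does not depend on $b\in\mathcal B$.

Now let $b\in\mathcal B$ be arbitrary, and approximate it by Diophantine values. The right side of (5.4) is continuous in $b$. The resolvents are norm continuous, and that of $H_1$ is compact. So the corresponding unit eigenvectors have a convergent subsequence, whose limit is a joint eigenvector. Thus the right side of (5.4) is a joint eigenvalue at $b$, for every $\rho$ on the half-line.

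There are countably many branches. This analytic function of $\rho$ therefore agrees with one of them on an uncountable set, hence everywhere. As $\rho\to\infty$, we have $t(X;\alpha)=D(X)+O(e^{-c\rho})$ and $2N\rho\,\mathbf a_{\mathbf n}\to\nu$. By Theorem 2.4, that branch has label $\mathbf n$. ∎

## 6. Examples

The one-instanton term of (4.1) gives
$$W_1=\frac1{1-q_1}\sum_k\prod_{l\ne k}\frac1{(1-\alpha_l/\alpha_k)(1-q_1\alpha_k/\alpha_l)}.$$

### 6.1. $N=2$

With $\beta=e^{-T_1}$ we find
$$-iW=-\cot\frac\hbar2\;\frac{R^4\beta}{1-2\beta\cos\hbar+\beta^2}+O(R^8).$$
The leading term matches the one-loop term $-\beta\cot(\hbar/2)$ under $\beta\leftrightarrow R^4\beta$. This is the exchange of the two rulings of $\mathbb P^1\times\mathbb P^1$, and (1.2) is the condition of [WZH].

### 6.2. $N=3$

Here $\mathfrak z=-q^3R^6$, and the lowest instanton class has $\Omega_{1,(1,1),-1}=1$. Put $v_1=a_1-a_2$ and $v_2=a_2-a_3$. The first equation of (4.9) is
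$$12\pi\rho\,v_1+2\theta(v_1)+\theta(v_1+v_2)-\theta(v_2)-i\log\varphi(-6\rho-v_1-v_2)+\dots=2\pi(n_1+1),$$
where the dots stand for higher classes. The second equation follows by exchanging the indices $1$ and $2$. This is the case tested numerically in [HM].

## Appendix A. Special functions

We use the conventions of [JKL, SS]. Faddeev's quantum dilogarithm is
$$\varphi(x)=\exp\Big(\frac14\int_{\mathbb R+i0}\frac{e^{-2ixt}}{\sinh(bt)\sinh(t/b)}\frac{dt}t\Big),\qquad|\operatorname{Im}x|<\varpi.$$
It extends meromorphically and is invariant under $b\mapsto1/b$. Its poles are the points $c_b+ib\mathbb Z_{\ge0}+ib^{-1}\mathbb Z_{\ge0}$, and its zeros are their negatives. Put
$$S(x)=\zeta_0^{-1}e^{-\pi ix^2/2}\varphi(x),\qquad\zeta_0=e^{\pi i(b^2+b^{-2})/24}. \tag{A.1}$$
Then
$$S(x-\tfrac{ib}2)=2\cosh(\pi bx)\,S(x+\tfrac{ib}2),\qquad S(x)S(-x)=1,\qquad \overline{S(x)}=S(-\bar x).$$
In horizontal strips,
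$$S(x)\sim(\zeta_0e^{\pi ix^2/2})^{\pm1}\qquad\text{as }\operatorname{Re}x\to\pm\infty. \tag{A.2}$$
In particular, $|S(x)|\le Ce^{-\pi|\operatorname{Re}x|\operatorname{Im}x}$ away from the poles.

For $\operatorname{Re}x<0$ we take the branch of $\log\varphi$ that vanishes at $-\infty$. For Diophantine $b$,
$$\log\varphi(x)=-\sum_{w\ge1}\frac{\mathbf e(x+c_b)^w}{w(1-q^{2w})}+(b\mapsto1/b), \tag{A.3}$$
since both sides decay and satisfy the same two functional equations. Uniformly for $b\in\mathcal B$,
$$|\log\varphi(x)|\le C(1+|\operatorname{Im}x|)\,e^{c\operatorname{Re}x},\qquad\operatorname{Re}x\le-1. \tag{A.4}$$
For $|\operatorname{Im}x|\le b/2$, this follows by moving the contour upward. The functional equation gives the general case.

Define the odd real analytic function $\theta$ on $\mathbb R$ by
$$e^{i\theta(x)}=-S(c_b+x)/S(c_b-x),\qquad\the\theta(0)=0. \tag{A.5}$$
For $x>0$ the inversion formula gives
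$$\theta(x)=\pi x^2+\frac\pi2-\frac{\pi(b^2+b^{-2})}6+i\log\varphi(c_b-x)+i\log\varphi(-c_b-x). \tag{A.6}$$
The multiple of $2\pi$ is fixed by continuity from $b=1$, where $\theta'(x)=2\pi x\coth\pi x$. By (A.3), the last two terms sum to
$$\sum_{w\ge1}\frac{\cot(\pi b^2w)}{w}\,\mathbf e(-wx)+(b\mapsto1/b).$$

## Appendix B. Proofs

### B.1. Proof of Lemma 2.1

The projection $\Pi=VV^*$ has a kernel of modulus $e^{-\pi|z-z'|^2/2}$. By Schur's test, $e^\phi\Pi e^{-\phi}$ is bounded for every Lipschitz function $\phi$. So the vectors $V^*(1_{|z|<L}V\psi)\in\mathcal D$ converge to $\psi$ in each norm (2.2) that is finite on $\psi$. This proves part 1.

By (2.2), the form of $1+H_k$ is $\int\mathsf m|V\psi|^2$, where
$$\mathsf m=1+\sum_{J,B}e^{-\pi b^2|\nabla\ell_{J,B}|^2/2}\,\mathbf e(\ell_{J,B}).$$
Put $\mathsf w=e^{-\pi bh}$ and $\Pi_b=\mathsf w^{-1}\Pi\mathsf w$, and define
$$\mathsf A=\Pi_{-b}\,\mathsf m\mathsf w^2\,\Pi_b+(1-\Pi_{-b})(1-\Pi_b).$$
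For real $b$ we have $\Pi_{-b}=\Pi_b^*$ and $c\le\mathsf m\mathsf w^2\le C$. So $\mathsf A$ is bounded and $\mathsf A\ge c$, uniformly for $b\le b_1$ and all $\rho$.

Let $f=\mathsf A^{-1}\mathsf wV\psi$. Applying $1-\Pi_b^*$ to $\mathsf Af=\mathsf wV\psi$ gives $f=\Pi_bf$. Thus $\mathsf wf=V\psi'$ for some $\psi'$ in the form domain. Pairing with $\mathsf w^{-1}V\chi$, for $\chi$ in the form domain, gives $(1+H_k)\psi'=\psi$. Hence
$$V(1+H_k)^{-1}=\mathsf w\,\mathsf A^{-1}\mathsf wV.$$

In this formula, $h$ may be frozen at a fixed value of $\rho$. Then $\mathsf w$, $\mathsf m\mathsf w^2$ and $\Pi_{\pm b}$ are norm holomorphic in $(b,\rho)$ for $\operatorname{Re}b>0$. For $k=1$, the function $h$ grows linearly in every direction, so $\mathsf wV$ is Hilbert–Schmidt. This proves part 2.

If $\phi$ has Lipschitz constant $\sigma_0\le1$, Schur's test gives $\|e^\phi\mathsf Ae^{-\phi}-\mathsf A\|\le C\sigma_0$. For small $\sigma_0$, a Neumann series proves part 3 for bounded $\phi$. Truncation gives the general case. ∎

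### B.2. Proof of Lemma 2.3

Let $\psi$ be a normalized branch and let $\rho$ be large. Put
$$\ell_j=p_j+x_j-x_{j-1}-2\rho,\qquad\mathsf k(p)=\sum\mathbf e(p_j)-N,\qquad v=\sum\|\mathbf e(\ell_j/2)\psi\|^2.$$
Then $\mathcal E:=E_1-N=\langle\mathsf k\rangle+v$, and $\mathcal E'=-4\pi bv$. In particular $\mathcal E$ is bounded. Lemma 2.1(3) therefore gives $\epsilon>0$ such that, uniformly in $\rho$,
$$\int e^{(2\pi b+2\epsilon)h}|V\psi|^2\le C. \tag{B.1}$$

We first derive a virial identity. Let $\mathsf m_\vartheta$ be the symbol, in the sense of Appendix B.1, of $1+H_1$ after the dilation $(x,p)\mapsto(e^\vartheta x,e^{-\vartheta}p)$. Let $\psi_\vartheta$ be the dilated eigenvector. For fixed $\rho$ and small $\vartheta$,
$$|\mathsf m_\vartheta-\mathsf m_0|\le C_\rho|\vartheta|\,e^{(2\pi b+\epsilon)h}.$$
So both vectors lie in both form domains, and $e^{\pi bh}V\psi_\vartheta$ converges weakly as $\vartheta\to0$. Since the two eigenvalues agree,
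$$\int(\mathsf m_\vartheta-\mathsf m_0)\,\overline{V\psi_\vartheta}\,V\psi=0.$$
Dividing by $\vartheta$ and using (B.1), we get $\int\partial_\vartheta\mathsf m_\vartheta|_{\vartheta=0}\,|V\psi|^2=0$.

The derivative of $\ell_j$ is $\ell_j-2p_j+2\rho$, which is at most $2\rho+2Nh$. Split the integral at $h=C\log\rho$ and use (B.1). This yields
$$\langle p\cdot\nabla\mathsf k\rangle\le(4\pi b\rho+C\log\rho)\,v+C\rho^{-4}. \tag{B.2}$$
By convexity, $p\cdot\nabla\mathsf k\ge\mathsf k$. Hence $\mathcal E\le-2\rho\mathcal E'+C\rho^{-4}$, and so $\mathcal E=O(\rho^{-1/2})$.

To improve this, put $g(p)=1-e^{-|p|^2}$. This function is entire and bounded in tubes, so $\|\mathbf e(\ell_j/2)g\psi\|\le C\|\mathbf e(\ell_j/2)\psi\|$. Pairing the eigenvalue equation with $g\psi$ gives
$$\langle g\,\mathsf k\rangle\le\mathcal E\langle g\rangle+Cv\le C(\mathcal E^2+v).$$
For real $t$ we have
$$t(e^t-1)\ge2(e^t-1-t)-\min(|t|^3,|t|).$$
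Thus $p\cdot\nabla\mathsf k\ge2\mathsf k-C|p|^2g^{1/2}$. By Cauchy–Schwarz and $\mathsf k\ge c|p|^2$,
$$\langle|p|^2g^{1/2}\rangle\le C\mathcal E^{1/2}(\mathcal E^2+v)^{1/2}\le C\rho^{-1/4}\mathcal E+C\rho^{1/2}v.$$
Substituting into (B.2), we obtain
$$(\rho^2\mathcal E)'\le C\rho^{-5/4}(\rho^2\mathcal E)+C\rho^{-3}.$$
Grönwall's inequality bounds $\rho^2\mathcal E$. ∎

### B.3. Proof of Theorem 3.2

Let $\psi$ be the eigenvector, viewed as a translation invariant function on $\mathbb R^N$. By (2.4), it is integrable on the hyperplane $\sum x_k=0$. For fixed $y$, put
$$I(u)=\int_{\mathbb R^N}\overline{\psi(x)}\,\Psi_u(x,y)\,dx,\qquad Q(u)=e^{-\pi iNu^2/2}I(u).$$

*Estimate in a strip.* For $|\kappa|<\varpi/2$ we may shift the diagonal integration, $x\mapsto x-i\kappa\mathbf 1$. By (A.2), the shifted kernel is bounded by
$$C\exp\big(-\pi\varpi|\sigma|+2\pi(\kappa-\operatorname{Im}u)\sigma-2\pi N\kappa\operatorname{Re}u\big).$$
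The integral converges when $|\kappa-\operatorname{Im}u|<\varpi/2$. Varying $\kappa$, we see that $Q$ is holomorphic for $|\operatorname{Im}u|<\varpi$ and satisfies (3.3) there.

*Nonvanishing.* Suppose that $I\equiv0$ for every $y$. By Fourier uniqueness, $\int_{\sum x_k=0}\bar\psi\,\Psi_0(x,y)\,dx=0$ for every $y$.

Replace $y$ by $y+t\mathbf 1$ and let $t\to+\infty$. Divide the kernel by a suitable factor that is independent of $x$ and has modulus $e^{-\pi\varpi\sigma}$. By (A.2), it then converges boundedly to
$$\exp\Big(\pi i\sum_k(2x_ky_{k+1}-x_k^2)\Big).$$
So the Fourier transform of $\bar\psi e^{-\pi i|x|^2}$ vanishes, a contradiction. Fix $y$ with $I\not\equiv0$.

*The equation in weak form.* Let $\chi(u)$ be a decaying complex Gaussian. Put
$$\Xi_\chi(x)=\iint\chi(u)\,\Psi_u(x+t\mathbf 1,y)\,du\,dt.$$
Integrating (3.1) gives, as functionals on $\mathcal D(\mathbb R^N/\mathbb R\mathbf 1)$,
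$$\sum_k(-1)^kH_k\,\Xi_{X^k\chi}=R^Nq^{N/2}\big[i^N\,\Xi_{\chi(\cdot+ib)}+i^{-N}\,\Xi_{(X^N\chi)(\cdot-ib)}\big]. \tag{B.3}$$

We claim that $\Xi_\chi$ lies in the domain of each $\mathbf e(\ell_{J,B}/2)$. This operator shifts $x_j$ by $-ib/2$ for $j\in J$. After we also shift $t$ by $ib/4$, every coordinate has moved by $\pm ib/4$. No poles are crossed, since $b/4<\varpi/2$.

By (A.2), the $j$-th factor of the kernel is then at most $Ce^{-\pi\varpi|x_j|\mp\pi bx_j/2}$, with the upper sign for $j\in J$. Now multiply by $\prod_{j\in B}e^{\pi b(x_j-x_{j-1})}$. Since $B\subseteq J$ and $(B-1)\cap J=\varnothing$, this only reverses some of the signs. The result is bounded by $C\exp(-\pi\sum|x_j|/2b)$, which proves the claim.

By Lemma 2.1(1), we may therefore pair (B.3) with $\psi$. This gives (3.2), tested against all decaying complex Gaussians.

*Continuation.* Put
$$\mathcal Q(x,k)=\int Q(u)\,e^{-\pi(u-x)^2-2\pi iku}\,du.$$
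The estimate in the strip gives
$$|\mathcal Q(x,k)|\le C\exp\big(-2\pi(\varpi-\varepsilon)\max(|k|,N|x|/2)\big).$$
Up to constant moduli and real translations of $(x,k)$, the operators $\mathsf T^{\pm1}$ act on $\mathcal Q$ as $e^{\mp2\pi bk}$, and $X$ acts as $e^{2\pi bx}$. Solving the weak equation for its larger shift term gives
$$|\mathcal Q(x,k)|\le Ce^{-2\pi b(|k|-N|x|/2)}\sup_{|x'-x|+|k'-k|\le C}|\mathcal Q(x',k')|.$$
Iterating, we obtain for every $M$
$$|\mathcal Q(x,k)|\le C_M\exp\big(-\pi N(\varpi-\varepsilon)|x|-M(|k|-N|x|/2)_+\big).$$
Fourier inversion in $k$, with $x=\operatorname{Re}u$, shows that $Q$ is entire and satisfies (3.3). Equation (3.2) then holds pointwise.

Finally, $Q^*(u)=\overline{Q(\bar u)}$ has the same properties. One of $Q+Q^*$ and $i(Q-Q^*)$ is nonzero, and both are real on $\mathbb R$. ∎

## References

[ACDKV] M. Aganagic, M. Cheng, R. Dijkgraaf, D. Krefl, C. Vafa, *Quantum geometry of refined topological strings*, JHEP 11 (2012) 019.

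[BKP1] O. Babelon, K. K. Kozlowski, V. Pasquier, *Baxter operator and Baxter equation for $q$-Toda and Toda$_2$ chains*, arXiv:1803.06196.

[BKP2] O. Babelon, K. K. Kozlowski, V. Pasquier, *Solution of Baxter equation for the $q$-Toda and Toda$_2$ chains by NLIE*, arXiv:1804.01749.

[BF] V. Buslaev, A. Fedotov, *On the difference equations with periodic coefficients*, Adv. Theor. Math. Phys. 5 (2001).

[DKS] C. Doran, M. Kerr, S. Sinha Babu, *$K_2$ and quantum curves*, arXiv:2110.08482.

[FM] G. Felder, M. Müller-Lennert, *Analyticity of Nekrasov partition functions*, Comm. Math. Phys. 364 (2018), arXiv:1709.05232.

[FHM] S. Franco, Y. Hatsuda, M. Mariño, *Exact quantization conditions for cluster integrable systems*, arXiv:1512.03061.

[GK] A. Goncharov, R. Kenyon, *Dimers and cluster integrable systems*, arXiv:1107.5588.

[GHM] A. Grassi, Y. Hatsuda, M. Mariño, *Topological strings from quantum mechanics*, Ann. Henri Poincaré 17 (2016).

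[Ha] Y. Hatsuda, *Comments on exact quantization conditions and non-perturbative topological strings*, arXiv:1507.04799.

[HM] Y. Hatsuda, M. Mariño, *Exact quantization conditions for the relativistic Toda lattice*, arXiv:1511.02860.

[JKL] S. Jeong, T. Kimura, N. Lee, *$Q$-operators, cluster mutations, and flavored Toda chain*, arXiv:2611.19436.

[KS] R. Kashaev, S. Sergeev, *Spectral equations for the modular oscillator*, Rev. Math. Phys. 30 (2018).

[Ka] T. Kato, *Perturbation theory for linear operators*, 2nd ed., Springer, 1976.

[KLS] S. Kharchev, D. Lebedev, M. Semenov-Tian-Shansky, *Unitary representations of $U_q(\mathfrak{sl}(2,\mathbb R))$, the modular double, and the multiparticle $q$-deformed Toda chains*, Comm. Math. Phys. 225 (2002).

[KP] T. Kimura, V. Pestun, *Quiver W-algebras*, Lett. Math. Phys. 108 (2018).

[KT] K. K. Kozlowski, J. Teschner, *TBA for the Toda chain*, arXiv:1006.2906.

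[LST] A. Laptev, L. Schimmer, L. Takhtajan, *Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves*, arXiv:1510.00045.

[LV] G. Lockhart, C. Vafa, *Superconformal partition functions and non-perturbative topological strings*, arXiv:1210.5909.

[NY] H. Nakajima, K. Yoshioka, *Instanton counting on blowup. II. K-theoretic partition function*, Transform. Groups 10 (2005).

[Ne] N. Nekrasov, *BPS/CFT correspondence: non-perturbative Dyson–Schwinger equations and $qq$-characters*, JHEP 03 (2016) 181.

[NPS] N. Nekrasov, V. Pestun, S. Shatashvili, *Quantum geometry and quiver gauge theories*, Comm. Math. Phys. 357 (2018).

[NS] N. Nekrasov, S. Shatashvili, *Quantization of integrable systems and four dimensional gauge theories*, XVIth International Congress on Mathematical Physics, World Scientific, 2010, 265–289.

[Ok] A. Okounkov, *Lectures on K-theoretic computations in enumerative geometry*, arXiv:1512.07363.

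[PG] V. Pasquier, M. Gaudin, *The periodic Toda chain and a matrix generalization of the Bessel function recursion relations*, J. Phys. A 25 (1992).

[Po] R. Poghossian, *Deforming SW curve*, arXiv:1006.4822.

[SS] G. Schrader, A. Shapiro, *On $b$-Whittaker functions*, arXiv:1806.00747.

[Sc] A. Sciarappa, *Exact relativistic Toda chain eigenfunctions from Separation of Variables and gauge theory*, arXiv:1706.05142.

[Su] B. Sutherland, *A brief history of the quantum soliton with new results on the quantization of the Toda lattice*, Rocky Mountain J. Math. 8 (1978).

[WZH] X. Wang, G. Zhang, M.-x. Huang, *New exact quantization condition for toric Calabi–Yau geometries*, Phys. Rev. Lett. 115 (2015) 121601.
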